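# An Exact Asymptotic Theory for the Cox Partial Likelihood in High Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Software for Cox regression reports coefficients, standard errors, likelihood-ratio tests and a baseline hazard. All of these rest on a theory in which the number $p$ of covariates is negligible next to the number $n$ of subjects. We determine their behavior when $p/n\to\kappa>0$, for Gaussian covariates with any covariance, an unspecified baseline hazard, and independent censoring with any distribution.

We obtain (1) an explicit threshold for the existence of the maximum partial likelihood estimate, (2) its bias and variance, (3) the limit of the Breslow estimator, and (4) the null distribution of the likelihood-ratio statistic, which is a rescaled chi-square. The limits solve three scalar equations coupled to a functional equation. This system had been predicted by the replica method. We prove that it has a unique solution and is correct throughout the region below the threshold. We also show how to correct tests and confidence intervals from the data alone. The proof applies the message passing argument of Sur and Candès to an auxiliary model in which the hazard is frozen at its limiting value.

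## 1 Introduction

### 1.1 Cox regression: the classical picture

The proportional hazards model [12] is the standard way to relate a survival time to covariates. A subject with covariates $X_i\in\mathbb R^p$ has an event time $T_i^\circ$ with
$$\mathbb P(T_i^\circ>t\mid X_i)=\exp\{-\Lambda_0(t)e^{X_i'\beta}\},$$
where the cumulative baseline hazard $\Lambda_0$ is unknown. Follow-up ends at a censoring time $C_i$, and we observe $T_i=T_i^\circ\wedge C_i$ and $\Delta_i=1\{T_i^\circ\le C_i\}$. Subjects with $\Delta_i=1$ are called events.

For a vector $\eta\in\mathbb R^n$ of linear predictors, put
$$S_\eta(t)=\frac1n\sum_{j:\,T_j\ge t}e^{\eta_j},\qquad \Lambda_\eta(t)=\frac1n\sum_{k:\,T_k\le t}\frac{\Delta_k}{S_\eta(T_k)},\qquad L(\eta)=\sum_k\Delta_k\{\log S_\eta(T_k)-\eta_k\}.$$
The maximum partial likelihood estimate (MPLE) $\hat\beta$ minimizes $b\mapsto L(Xb)$. With $\hat\eta=X\hat\beta$, the Breslow estimator [9] of $\Lambda_0$ is $\hat\Lambda=\Lambda_{\hat\eta}$. For fixed $p$, classical theory [2] gives three guarantees:

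1. $\hat\beta$ is approximately normal around $\beta$, with standard errors $\mathrm{se}_j$ read from the inverse Hessian.
2. $\hat\Lambda$ converges to $\Lambda_0$.
3. Twice the log-likelihood ratio (LLR) for $k$ null coefficients converges to $\chi^2_k$.

### 1.2 What changes in high dimensions

Sur and Candès [23] showed that the corresponding guarantees for logistic regression fail when $p$ is a fixed fraction of $n$, and they found the correct limits. Simulations show similar failures for the Cox model [11, 26]. Three features make this model harder to analyze.

**The loss is not a sum over subjects.** Each term involves a whole risk set. Equivalently, one profiles out a nuisance parameter with one coordinate per event. The limiting equations therefore contain an unknown function.

**The loss is very sensitive to single coordinates.** Raising one predictor by $\varepsilon\sqrt n$ can increase $L$ by order $n^{3/2}$ and flatten its Hessian. Closeness in mean square, which is what the standard tools provide, says little about $L$.

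**The risk sets become small.** The last terms of $L$ are averages over only a few subjects.

### 1.3 Our contribution

We find the threshold below which the MPLE exists. Below it, we derive the limiting behavior of the coefficients, the Breslow estimator, the reported standard errors and the LLR. We use no penalty, no discretization of the hazard and no bound on the length of follow-up.

The key idea comes from [23]: start an approximate message passing (AMP) algorithm at the fixed point of its state evolution, and use convexity to show that it tracks the estimator. We run this algorithm on a *separable* Poisson loss whose offset is the eventual limit of the Breslow estimator. The functional equation in our system says exactly that the iterates are then nearly stationary for the partial likelihood too.

The sensitivity of $L$ is handled by a second observation. The gradient of $L$ always has $\ell_1$ norm at most $2n$, and at the MPLE it lies in the kernel of $X'$. On this random subspace the normalized $\ell_1$ and $\ell_2$ norms are comparable, so the gradient has Euclidean norm $O(\sqrt n)$.

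### 1.4 Prior work

The use of a stationary AMP to analyze an M-estimator goes back to Donoho and Montanari [14]. For logistic regression, the existence threshold is in [10], the limit theory is in [23, 24], and general covariances are treated in [27]. See [22] for a recent development. These papers concern separable losses. Results on the Cox model under sparsity, such as [15], concern a different regime.

Coolen, Barrett, Paga and Perez-Vicente [11] analyzed Cox regression with $p\asymp n$ by the nonrigorous replica method. Massa, Mozeika and Coolen [20] included censoring, and our system (3) is their prediction up to notation. Massa and Coolen [19] proposed, also heuristically, a message passing algorithm for penalized Cox regression and estimators of the order parameters. Massa [18] proved an analogous result for a ridge-penalized model whose hazard is constant on a fixed number of intervals.

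The closest rigorous work on the partial likelihood is by Zhang, Zhou and Ye [26]. Using the convex Gaussian min-max theorem, they studied the existence transition, the error of the MPLE and the normality of null coordinates. Their description is implicit: it involves random optimization problems in $n$ variables, including the Moreau envelope of the loss, whose limits are not identified. To the best of our knowledge, the explicit threshold, the solvability and validity of (3), the limit of the Breslow estimator and the law of the LLR have not been proved before.

We borrow two further ideas. Solving a state evolution system through a convex program in Hilbert space follows Bellec and Koriyama [6], who treat separable losses. Estimating the limiting constants from residuals follows [5, 19, 25].

## 2 Main Results

**Setting.** The subjects are i.i.d., $X_i\sim\mathcal N(0,\Sigma)$ with $\Sigma$ positive definite, and $p/n\to\kappa\in(0,1)$. The function $\Lambda_0$ is continuous and increases strictly from $0$ to $\infty$. The censoring time $C_i\in(0,\infty]$ is independent of $(X_i,T_i^\circ)$. The law of $C_i$, the function $\Lambda_0$ and the signal strength $\gamma=(\beta'\Sigma\beta)^{1/2}$ do not depend on $n$.

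Let $W=(Z,T,\Delta)$ describe a generic subject with linear predictor $\gamma Z$, where $Z\sim\mathcal N(0,1)$. Let $G\sim\mathcal N(0,1)$ be independent of $W$, and put $\mathcal T=\{t\ge0:\mathbb P(T\ge t)>0\}$. Note that $T>0$, that event times have no atoms, and that every nondegenerate subinterval of $\mathcal T$ contains an event with positive probability.

### 2.1 When does the MPLE exist?

Define
$$\kappa_\star=\inf_{x,\,m}\ \mathbb E\Big[\Delta\,(G+xZ-m(T))^2+(1-\Delta)\,(G+xZ-m(T))_+^2\Big],\tag{1}$$
where $x\in\mathbb R$ and $m$ ranges over bounded nonincreasing functions.

**Theorem 1.** *If $\kappa<\kappa_\star$, the MPLE exists and is unique with probability tending to one. If $\kappa>\kappa_\star$, the probability that it exists tends to zero.*

Let $\pi_0=\mathbb P(\Delta=1)$. The first term in (1) is at least $\pi_0$, and the choice $x=0$, $m=0$ gives an upper bound. Thus
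$$\pi_0\le\kappa_\star\le(1+\pi_0)/2.$$
In particular, $\kappa_\star=1$ without censoring. If $\gamma=0$ and $\Delta$ is independent of $T$, Jensen's inequality reduces (1) to $\min_{m\in\mathbb R}\{\pi_0(1+m^2)+(1-\pi_0)\mathbb E(G-m)_+^2\}$.

### 2.2 A system with an unknown function

The unknowns are $a\in\mathbb R$, $\sigma>0$, $\lambda>0$ and a nondecreasing function $\Lambda:\mathcal T\to[0,\infty)$. They determine random variables $\xi,\eta,w,r$ through
$$\xi=aZ+\sqrt\kappa\,\sigma G,\qquad \eta+\lambda\Lambda(T)e^\eta=\xi+\lambda\Delta,\qquad w=\Lambda(T)e^\eta,\qquad r=\Delta-w.\tag{2}$$
With $S(t)=\mathbb E[e^\eta1\{T\ge t\}]$, the system is
$$\left\{\begin{aligned}\kappa^2\sigma^2&=\lambda^2\,\mathbb E r^2,\\ 0&=\mathbb E[rZ],\\ 1-\kappa&=\mathbb E\big[(1+\lambda w)^{-1}\big],\\ \Lambda(t)&=\mathbb E\big[\Delta1\{T\le t\}/S(T)\big],\qquad t\in\mathcal T.\end{aligned}\right.\tag{3}$$

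**Theorem 2.** *If $\kappa<\kappa_\star$, the system (3) has exactly one solution $(a_\star,\sigma_\star,\lambda_\star,\Lambda_\star)$. Moreover, $a_\star>0$ if $\gamma>0$ and $a_\star=0$ if $\gamma=0$. If $\kappa>\kappa_\star$, there is no solution.*

Put $\alpha_\star=a_\star/\gamma$, with $\alpha_\star=1$ if $\gamma=0$, and
$$\omega_\star=\kappa\sigma_\star^2/\lambda_\star.$$

### 2.3 The coefficients and the baseline hazard

Let $\nu_j^2=1/(\Sigma^{-1})_{jj}$ be the variance of covariate $j$ given the others.

**Theorem 3.** *Let $\kappa<\kappa_\star$.*

*(a) In probability, $\hat\beta'\Sigma\beta\to\alpha_\star\gamma^2$ and $(\hat\beta-\alpha_\star\beta)'\Sigma(\hat\beta-\alpha_\star\beta)\to\kappa\sigma_\star^2$.*

*(b) For every $\tau\in\mathcal T$, $\sup_{t\le\tau}|\hat\Lambda(t)-\Lambda_\star(t)|\to0$ in probability.*

*(c) For any coordinate with $\sqrt n\,\nu_j\beta_j=O(1)$,*
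$$\sqrt n\,\nu_j(\hat\beta_j-\alpha_\star\beta_j)\xrightarrow{d}\mathcal N(0,\sigma_\star^2),\qquad \frac{\hat\beta_j-\alpha_\star\beta_j}{\mathrm{se}_j}\xrightarrow{d}\mathcal N(0,\omega_\star).$$

Thus $\alpha_\star$ is a multiplicative bias, and $\omega_\star$ is the ratio of the limiting variance to the reported one.

### 2.4 The likelihood-ratio test

**Theorem 4.** *Let $\kappa<\kappa_\star$ and fix $k$. If $\beta_{j_1}=\dots=\beta_{j_k}=0$, the log partial likelihood ratio for this hypothesis satisfies*
$$2\,\mathrm{LLR}\xrightarrow{d}\omega_\star\,\chi^2_k.$$

The departure from the classical limit can be arbitrarily large. Appendix C shows that, with no signal and no censoring, $\omega_\star\ge c/\sqrt{1-\kappa}$ for an absolute constant $c>0$.

## 3 Adjusting Inference from the Residuals

The constants above depend on the unknown signal strength and censoring law. They can nevertheless be estimated without solving (3).

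Let $\hat w_i=\hat\Lambda(T_i)e^{\hat\eta_i}$, so that $\hat r_i=\Delta_i-\hat w_i$ are the usual martingale residuals. Define $\hat\lambda$ and $\hat\omega$ by
$$\frac1n\sum_i\frac1{1+\hat\lambda\hat w_i}=1-\frac pn,\qquad \hat\omega=\frac{\hat\lambda\|\hat r\|^2}{p}.$$
These suffice for testing.

For confidence intervals we also need the bias. Put $\hat\xi=\hat\eta-\hat\lambda\hat r$ and $\hat a=(\|\hat\xi\|^2/n-\hat\omega\hat\lambda)_+^{1/2}$. Fix a time $u$ in the interior of $\mathcal T$, and let $\hat q$ be the Kaplan–Meier estimate of $q=\mathbb P(T^\circ>u)$. Define
$$\varphi_q(\gamma)=-q^{-1}\,\mathbb E[Z\exp(-ye^{\gamma Z})],\qquad\text{where $y$ solves }\ \mathbb E\exp(-ye^{\gamma Z})=q.$$
Let $\hat\gamma$ solve $\hat a\,\varphi_{\hat q}(\hat\gamma)=-\operatorname{Ave}\{\hat\xi_i:T_i\ge u\}$, and set $\hat\alpha=\hat a/\hat\gamma$.

**Theorem 5.** *Let $\kappa<\kappa_\star$. Then $\hat\omega\to\omega_\star$ in probability, so $2\,\mathrm{LLR}/\hat\omega\xrightarrow{d}\chi_k^2$ under the null. If $\gamma>0$, then also $\hat\alpha\to\alpha_\star$ in probability, and for coordinates as in Theorem 3(c),*
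$$\frac{\hat\beta_j-\hat\alpha\beta_j}{\sqrt{\hat\omega}\ \mathrm{se}_j}\xrightarrow{d}\mathcal N(0,1).$$

## 4 Mathematical Arguments

We write "w.h.p." for "with probability tending to one". Section 4.2 constructs a solution of (3). Sections 4.3–4.6 show that *any* solution describes the MPLE, and Section 4.7 completes the proofs.

### 4.1 Whitening and basic estimates

Choose an orthogonal matrix $O$ with $O\Sigma^{1/2}\beta=\gamma e_1$. Replace $X_i$ by $n^{-1/2}O\Sigma^{-1/2}X_i$, and $\hat\beta$ by $\hat b=\sqrt n\,O\Sigma^{1/2}\hat\beta$. From now on $X$ has i.i.d. $\mathcal N(0,1/n)$ entries. Its first column is $(Z_i/\sqrt n)_i$, and the remaining block $A$ is independent of the variables $W_i=(Z_i,T_i,\Delta_i)$. Put $F(b)=L(Xb)$.

**Lemma 1.** *There are $C,c_0,\varepsilon_0>0$, depending only on $\kappa$, such that w.h.p. $\|X\|\le3$ and:*

*(i) $\|z\|\le C(\|z\|_1/\sqrt n+\|X'z\|)$ for all $z\in\mathbb R^n$;*

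*(ii) $\|(Xb-y\mathbf 1)_J\|\ge c_0\|b\|$ for all $b\in\mathbb R^p$, $y\in\mathbb R$ and $J\subset[n]$ with $|J|\ge(1-\varepsilon_0)n$.*

Part (i) is a form of Kashin's theorem [17]. Appendix A contains the short proof of the lemma.

For an event $k$, let $\pi_k$ be the probability vector with entries $e^{\eta_j}1\{T_j\ge T_k\}/(nS_\eta(T_k))$. Differentiation gives
$$-\partial_jL(\eta)=\Delta_j-\Lambda_\eta(T_j)e^{\eta_j},\qquad h'\nabla^2L(\eta)h=\sum_k\Delta_k\min_y\sum_j\pi_{kj}(h_j-y)^2.\tag{4}$$
Since $\Lambda_\eta(T_j)e^{\eta_j}=\sum_k\Delta_k\pi_{kj}$, we have $\|\nabla L(\eta)\|_1\le2n$.

If the risk set of event $k$ has $n_k$ members, Jensen's inequality gives
$$\log S_\eta(T_k)\ge\log(n_k/n)-\|\eta\|/\sqrt{n_k}\ge-(\sqrt n+\|\eta\|)/\sqrt{n_k}.$$
The $n_k$ are distinct positive integers. Hence, for every set $I$ of events,
$$-3\sqrt{|I|}\,(\sqrt n+\|\eta\|)\le\sum_{k\in I}\{\log S_\eta(T_k)-\eta_k\}\le|I|\log S_\eta(0)+\sqrt{|I|}\,\|\eta\|.\tag{5}$$

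Let $L_\tau$ be the part of $L$ that comes from events with $T_k\le\tau$. Define the convex set $\mathcal D_K=\{\eta:\|\eta\|\le K\sqrt n,\ L(\eta)\le Kn\}$. Fix $u_1>0$ in the interior of $\mathcal T$ with $\mathbb P(T<u_1)<\varepsilon_0/2$.

**Lemma 2.** *Fix $K>0$.*

*(i) For each positive $u\in\mathcal T$ there is $K'$ such that, w.h.p., $S_\eta(u)\le K'$ for all $\eta\in\mathcal D_K$.*

*(ii) There is $c>0$ such that the following holds w.h.p. For each segment in $\mathcal D_K$ there is a set $J$ with $|J|\ge(1-\varepsilon_0)n$ such that, for all $\zeta$ on the segment, all $\tau\ge u_1$ and all $h$,*
$$h'\nabla^2L_\tau(\zeta)h\ge c\min_y\|(h-y\mathbf 1)_J\|^2.$$

*Proof.* (i) W.h.p. the number $N$ of events in $[0,u]$ is at least a constant times $n$. For these events $S_\eta(T_k)\ge S_\eta(u)$. Applying (5) to the others gives $Kn\ge N\log S_\eta(u)-(3+4K)n$.

(ii) Let $K_1=2K/\sqrt{\varepsilon_0}$. Let $J$ consist of those $j$ with $T_j\ge u_1$ at which both endpoints of the segment are at least $-K_1$. By Markov's inequality $J$ has the stated size. For $j\in J$ and an event $k$ with $T_k\in[u_1/2,u_1]$, part (i) at $u_1/2$ gives $\pi_{kj}\ge e^{-K_1}/(nK')$. The number of such events is of order $n$, so the claim follows from (4). ∎

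### 4.2 Solving the system

**Proposition 1.** *If $\kappa<\kappa_\star$, then (3) has a solution.*

*Proof.* We work in the Hilbert space of square-integrable functions of $(W,G)$. Put
$$\mathcal S_\eta(t)=\mathbb E[e^\eta1\{T\ge t\}],\qquad \mathcal L(\eta)=\mathbb E[\Delta\{\log\mathcal S_\eta(T)-\eta\}].$$
With $U(t)=\mathbb P(T\ge t)$, Jensen's inequality and the bound $\mathbb P(U(T)\le x)\le x$ give
$$\log\mathcal S_\eta(t)\ge-(1+\|\eta\|)/\sqrt{U(t)},\qquad \mathbb E\,U(T)^{-1/2}\le2.\tag{6}$$
So $\mathcal L$ takes values in $(-\infty,\infty]$. It is convex by Hölder's inequality and lower semicontinuous by Fatou's lemma and (6). It is therefore weakly lower semicontinuous.

Let $\Pi$ be the orthogonal projection onto $Z^\perp$. We minimize $\mathcal L$ subject to
$$\Gamma(\eta):=\sqrt{1-\kappa}\,\|\Pi\eta\|-\mathbb E[\eta G]\le0.$$

*Step 1: a minimizer exists.* The set $\mathcal A=\{\mathcal L\le\mathcal L(0),\ \Gamma\le0\}$ is closed, convex and contains $0$. It suffices to show that it is bounded.

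Suppose not. Then there are $\eta_k\in\mathcal A$ with $\|\eta_k\|\to\infty$ such that $h_k=\eta_k/\|\eta_k\|$ converges weakly to some $h$. The constraint gives
$$1\le(\mathbb Eh_kZ)^2+(\mathbb Eh_kG)^2/(1-\kappa),$$
so $h\ne0$. By convexity and weak closedness, $yh\in\mathcal A$ for all $y>0$.

Let $m(t)$ be the essential supremum of $h$ on $\{T\ge t\}$. This function is nonincreasing. Considering a countable dense set of times that includes its discontinuities shows that $h\le m(T)$ almost surely. As $y\to\infty$, $y^{-1}\log\mathcal S_{yh}(t)\to m(t)$. Fatou's lemma and (6) then give $\mathbb E[\Delta(m(T)-h)]\le0$. Hence $h=m(T)$ on $\{\Delta=1\}$.

Clip $h$ and $m$ at $\pm M$, use (1), and let $M\to\infty$. This yields
$$\|G+xZ-yh\|^2\ge\kappa_\star\qquad\text{for all }x\in\mathbb R,\ y>0.$$
Also $\Pi h\ne0$. Otherwise $Z$ would be a function of $T^\circ$ on $\{\Delta=1\}$, whereas $Z$ has a density given $T^\circ$. Optimizing over $x,y$ and using $\Gamma(h)\le0$, we obtain
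$$\kappa_\star\le1-(\mathbb EhG)^2/\|\Pi h\|^2\le\kappa,$$
a contradiction.

*Step 2: optimality conditions.* Let $\eta$ be a minimizer. Since $\Gamma(G)<0$ and $\mathcal L(G)<\infty$, Slater's condition holds. There is thus $\mu\ge0$ such that $\eta$ minimizes $\mathcal L+\mu\Gamma$ and $\mu\Gamma(\eta)=0$.

Write $S=\mathcal S_\eta$. It is finite at all positive times because $\mathcal L(\eta)<\infty$. Define $\Lambda$ by the last line of (3), and put $w=\Lambda(T)e^\eta$ and $r=\Delta-w$. Fubini's theorem gives $\mathbb Ew=\mathbb E\Delta$ and
$$\mathbb E[r1\{T\ge t\}]=-\Lambda(t)S(t)<0,\qquad 0<t\in\mathcal T.\tag{7}$$
By dominated convergence and Fubini's theorem, the derivative of $\mathcal L$ at $\eta$ in a bounded direction $h$ is $-\mathbb E[rh]$. By (7), $r\ne0$. Therefore $\mu>0$ and $\Gamma(\eta)=0$.

Put $v=\Pi\eta$. Suppose $v=0$. Then $r$ depends only on $W$. For $h$ equal to $G$ clipped at a large level, we have $\mathbb E[rh]=0$ and $\Gamma(\eta+\varepsilon h)=\varepsilon\Gamma(h)<0$ for $\varepsilon>0$. This contradicts optimality.

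So $v\ne0$, and $\Gamma$ is differentiable at $\eta$. With $s=\|v\|/\sqrt{1-\kappa}$, stationarity reads $r=\mu(v/s-G)$. Set $\lambda=s/\mu$, $\sigma=s/\sqrt\kappa$ and $a=\mathbb E[\eta Z]$. Then $\eta=aZ+sG+\lambda r$, which is (2).

*Step 3: the scalar equations.* Since $v$ and $G$ are orthogonal to $Z$, we have $\mathbb E[rZ]=0$. The equality $\Gamma(\eta)=0$ gives $\lambda\mathbb E[rG]=-\kappa s$. Expanding $\|sG+\lambda r\|^2=(1-\kappa)s^2$ then gives $\lambda^2\mathbb Er^2=\kappa s^2=\kappa^2\sigma^2$. Finally, $\partial\eta/\partial\xi=(1+\lambda w)^{-1}$, so Gaussian integration by parts turns $\lambda\mathbb E[rG]=-\kappa s$ into the third equation. ∎

### 4.3 Message passing with a frozen hazard

Until the end of Section 4.6, fix any solution $(a,\sigma,\lambda,\Lambda)$ of (3). Then $r$ is square integrable. So is $e^\eta$, because $\eta\le\xi+\lambda$.

Call a measurable function $f(v,W)$ *regular* if it is Lipschitz in $v$, uniformly in $W$, and $\mathbb Ef(0,W)^2<\infty$. Using (2) with $\xi=aZ+v$ defines regular functions $\eta(v,W)$, $w(v,W)$ and $r(v,W)$. Here $\eta(v,W)$ is the proximal map, with step $\lambda$ and evaluated at $\xi$, of the Poisson loss $x\mapsto\Lambda(T)e^x-\Delta x$.

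Let $g=\lambda r/\kappa$. For $V\sim\mathcal N(0,\kappa\sigma^2)$ independent of $W$, the system gives
$$\mathbb Eg(V,W)^2=\sigma^2,\qquad\mathbb E\,\partial_vg(V,W)=-1.\tag{8}$$
Start from $\theta^0=\sigma\mathbf 1\in\mathbb R^{p-1}$ and $v^0=A\theta^0$. With $g$ acting coordinatewise, iterate
$$\theta^{\ell+1}=\theta^\ell+A'g(v^\ell,W),\qquad v^{\ell+1}=A\theta^{\ell+1}-\kappa\,g(v^\ell,W).\tag{9}$$

We use the following special case of [7, Theorem 1], which extends [4].

**State evolution.** *Let $g$ be regular and satisfy (8). Let $(V_\ell,V_{\ell+1})$ be a centered Gaussian pair, independent of $W$, with variances $\kappa\sigma^2$ and correlation $\rho_\ell$, where*
$$\rho_0=0,\qquad\sigma^2\rho_{\ell+1}=\mathbb E[g(V_\ell,W)g(V_{\ell+1},W)].$$
*Then, in probability, $\|\theta^\ell\|^2/p\to\sigma^2$ and $\langle\theta^\ell,\theta^{\ell+1}\rangle/p\to\sigma^2\rho_\ell$. For regular $f_1,f_2$ and $\ell'\in\{\ell,\ell+1\}$,*
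$$\frac1n\sum_if_1(v_i^\ell,W_i)f_2(v_i^{\ell'},W_i)\to\mathbb E[f_1(V_\ell,W)f_2(V_{\ell'},W)].$$

To obtain this form, apply [7] conditionally on the $W_i$. The limits required there exist by the strong law of large numbers. The Onsager coefficients tend to $-1$ and $\kappa$, and replacing them by their limits changes each fixed iterate by $o_P(\sqrt n)$.

The recursion has the form $\rho_{\ell+1}=\Phi(\rho_\ell)$. By the Hermite expansion of $g(\cdot,W)$, $\Phi$ is a power series with nonnegative coefficients, $\Phi(1)=1$, and
$$\Phi'(1)=\kappa\,\mathbb E(\partial_vg)^2=\frac1\kappa\,\mathbb E\Big(\frac{\lambda w}{1+\lambda w}\Big)^2<\frac1\kappa\,\mathbb E\frac{\lambda w}{1+\lambda w}=1.$$
Hence $1-\rho_{\ell+1}\le\Phi'(1)(1-\rho_\ell)$, and $\rho_\ell\to1$.

Write $Y=o_*(1)$ if $\lim_\ell\limsup_n\mathbb P(|Y|>\varepsilon)=0$ for every $\varepsilon>0$. Let $\xi^\ell,\eta^\ell,w^\ell,r^\ell$ be the vectors obtained from $v^\ell$, and let $b^\ell=(a\sqrt n,\theta^\ell)$. For $\ell\ge1$, (9) gives
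$$Xb^\ell-\eta^\ell=\lambda(r^{\ell-1}-r^\ell),\qquad \lambda A'r^\ell=\kappa(\theta^{\ell+1}-\theta^\ell).$$
Also $n^{-1}\sum_iZ_ir_i^\ell\to\mathbb E[rZ]=0$. Since $\rho_\ell\to1$, we conclude that
$$\|Xb^\ell-\eta^\ell\|+\|X'r^\ell\|=o_*(\sqrt n).\tag{10}$$

### 4.4 The iterates track the MPLE

**Proposition 2.** *There are $K,c>0$ such that, w.h.p., $F$ has a unique minimizer $\hat b$, with $X\hat b\in\mathcal D_K$ and $H:=\nabla^2F(\hat b)\succeq cI$. Moreover, $\|\hat b-b^\ell\|=o_*(\sqrt n)$.*

*Proof.* Fix a small $\varepsilon>0$. The constants below do not depend on $\varepsilon$ or on the parameters $\tau,M,\ell$ chosen next.

*Step 1: a nearly stationary point.* For $M>0$ and $\tau\ge u_1$ in $\mathcal T$, put $\bar\eta=\eta^\ell\wedge M$ and $\bar r=-\nabla L_\tau(\bar\eta)$. Thus
$$\bar r_i=\Delta_i1\{T_i\le\tau\}-\Lambda_{\bar\eta}(T_i\wedge\tau)e^{\bar\eta_i}.$$
State evolution gives $S_{\bar\eta}(t)\to S^M(t):=\mathbb E[e^{\eta\wedge M}1\{T\ge t\}]$, and likewise for right limits. By monotonicity the convergence is uniform in $t$. Since $S^M(\tau)>0$, the function $\Lambda_{\bar\eta}$ converges uniformly on $[0,\tau]$ to $\Lambda^M(t):=\mathbb E[\Delta1\{T\le t\}/S^M(T)]$. Therefore
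$$\frac1n\|\bar r-r^\ell\|^2\to\mathbb E\big(\Delta1\{T\le\tau\}-\Lambda^M(T\wedge\tau)e^{\eta\wedge M}-r\big)^2.$$

The limit does not depend on $\ell$. By the last equation of (3), $\Lambda^M\downarrow\Lambda$ as $M\to\infty$. Dominated convergence shows that the limit vanishes when first $M\to\infty$ and then $\tau\uparrow\sup\mathcal T$. Similarly, $\|\bar\eta-\eta^\ell\|^2/n\to\mathbb E(\eta-M)_+^2$.

Using (10), we can therefore fix $\tau$ and $M$ so that, for every large $\ell$, w.h.p. at most $\varepsilon^2n$ events occur after $\tau$ and
$$\|Xb^\ell-\bar\eta\|\le\varepsilon\sqrt n,\quad\|X'\bar r\|\le\varepsilon\sqrt n,\quad\|\bar\eta\|+\|\bar r\|\le C\sqrt n,\quad S_{\bar\eta}(0)\le C.\tag{11}$$

*Step 2: comparing losses.* Let $\check b$ minimize $F$ over the ball $\|b-b^\ell\|\le\sqrt n$. Put $\check\eta=X\check b$ and $\check r=-\nabla L(\check\eta)$. Then $X'\check r=\mu(\check b-b^\ell)$ for some $\mu\ge0$, and $\mu=0$ unless $\check b$ is on the boundary.

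Since $\|\check r\|_1\le2n$, Lemma 1(i) gives $\|\check r\|\le C(1+\mu)\sqrt n$. By convexity, for $\varepsilon\le1/C$,
$$L(\check\eta)-L(\bar\eta)\le\langle\check r,\bar\eta-Xb^\ell\rangle+\langle X'\check r,b^\ell-\check b\rangle\le C(1+\mu)\varepsilon n-\mu n\le C\varepsilon n.$$
By (5) and (11), both $\bar\eta$ and $\check\eta$ lie in $\mathcal D_K$ for a constant $K$. Applying (5) to the events after $\tau$ gives
$$L_\tau(\check\eta)-L_\tau(\bar\eta)\le C\varepsilon n.\tag{12}$$

*Step 3: curvature.* Let $h=\check\eta-\bar\eta=X(\check b-b^\ell)+(Xb^\ell-\bar\eta)$. By (11), $|\langle\bar r,h\rangle|\le C\varepsilon n$. Taylor's formula, Lemma 2(ii) and (12) now give
$$\min_y\|(h-y\mathbf 1)_J\|^2\le C\varepsilon n.$$
By Lemma 1(ii), $\|\check b-b^\ell\|\le C\sqrt{\varepsilon n}$.

For small $\varepsilon$, the point $\check b$ is interior to the ball, so it is a global minimizer. Lemmas 2(ii) and 1(ii) give $\nabla^2F(\check b)\succeq cI$, which also implies uniqueness. Since $\varepsilon$ was arbitrary, the proof is complete. ∎

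Writing $\hat b=(\hat b_1,\hat b_\perp)$, we have in particular, in probability,
$$\hat b_1/\sqrt n\to a,\qquad\|\hat b_\perp\|^2/p\to\sigma^2.\tag{13}$$
If $\gamma=0$, the law of $\hat b_1$ is symmetric, so $a=0$. Undoing the whitening gives Theorem 3(a).

### 4.5 The hazard, the residuals and the Hessian

**Proposition 3.** *In probability, $\hat\Lambda\to\Lambda$ uniformly on $[0,\tau]$ for each $\tau\in\mathcal T$, and $n^{-1}\operatorname{tr}H^{-1}\to\lambda$. Moreover, $\|\hat\eta-\eta^\ell\|+\|\hat r-r^\ell\|=o_*(\sqrt n)$.*

*Proof.* The claim about $\hat\eta$ follows from (10) and Proposition 2.

*The hazard.* Since $X'\hat r=0$, Lemma 1(i) gives $\|\hat w\|\le C\sqrt n$. Fix a positive $u\in\mathcal T$. The events in $[u/2,u]$ and Lemma 2(i) show that $\hat\Lambda(u)\ge c_u>0$ w.h.p. Hence
$$\sum_{j:\,T_j\ge u}e^{2\hat\eta_j}\le\|\hat w\|^2/c_u^2\le C_un.\tag{14}$$
It follows that $0\le S_{\hat\eta}(t)-S_{\hat\eta\wedge M}(t)\le C_ue^{-M}$ for all $t\ge u$. For fixed $M$, we also have $\sup_t|S_{\hat\eta\wedge M}(t)-S_{\eta^\ell\wedge M}(t)|=o_*(1)$. Therefore $S_{\hat\eta}\to S$ uniformly on $[u,\infty)$.

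For $u\le\tau$, the events before $u$ contribute to $\hat\Lambda$ at most their proportion divided by $S_{\hat\eta}(\tau)$. Letting $u\downarrow0$ proves the convergence of $\hat\Lambda$, which is Theorem 3(b).

*The residuals.* By the convergence of $\hat\eta$ and $\hat\Lambda$, for each $\varepsilon>0$ the proportion of indices with $|\hat w_i-w_i^\ell|>\varepsilon$ is $o_*(1)$. Both vectors have norm at most $C\sqrt n$ w.h.p., so Cauchy–Schwarz gives $\|\hat w-w^\ell\|_1=o_*(n)$. Lemma 1(i), applied to $\hat r-r^\ell$ together with (10), yields $\|\hat r-r^\ell\|=o_*(\sqrt n)$.

*The Hessian.* By (4),
$$H=X'(\operatorname{diag}\hat w-B)X,\qquad B=\sum_k\Delta_k\pi_k\pi_k'\succeq0.$$
Every event has $\|\pi_k\|^2\le1$. For events in $[u,\tau]$, (14) gives $\|\pi_k\|^2\le C_{u,\tau}/n$. Letting $u\downarrow0$ and $\tau\uparrow\sup\mathcal T$ shows that $\operatorname{tr}B=o_P(n)$.

Put $H^\ell=X'\operatorname{diag}(w^\ell)X$. Then $H-H^\ell$ has nuclear norm $o_*(n)$. By the resolvent identity, for fixed $z>0$,
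$$\operatorname{tr}(H+z)^{-1}-\operatorname{tr}(H^\ell+z)^{-1}=o_*(n).\tag{15}$$

The weights $w^\ell$ depend on $A$ only through $2\ell+1$ adaptively chosen products with $A$ or $A'$. We use Gaussian conditioning [4, 8]. Let $P$ and $Q$ project onto the orthogonal complements of the left and right query vectors. Given the $W_i$ and these products, $PAQ$ has the law of a fresh Gaussian matrix multiplied by $P$ and $Q$. If $A_1$ is an independent copy of $A$, then
$$\tilde A=PAQ+A_1-PA_1Q$$
has the law of $A$ and is independent of $w^\ell$. The difference $A-\tilde A$ has rank at most $2\ell+1$.

Replacing $A$ by $\tilde A$, and the first column of $X$ by a fresh one, thus changes $\operatorname{tr}(H^\ell+z)^{-1}$ by $O(\ell/z)$. After this replacement the weights are independent of the matrix, and their empirical law converges to that of $w$. The Marchenko–Pastur theorem for such weighted matrices [21] states that $n^{-1}$ times the resolvent trace converges to the unique positive root $\lambda(z)$ of
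$$\kappa=z\lambda(z)+\mathbb E\frac{\lambda(z)w}{1+\lambda(z)w}.$$
By (15), $n^{-1}\operatorname{tr}(H+z)^{-1}\to\lambda(z)$. As $z\downarrow0$, $\lambda(z)\to\lambda$ by the third equation of (3). Finally, $H\succeq cI$ gives $|\operatorname{tr}H^{-1}-\operatorname{tr}(H+z)^{-1}|\le pz/c^2$. ∎

### 4.6 The distribution of a coordinate and of the LLR

Let $E$ be a $p\times k$ matrix with orthonormal columns orthogonal to $e_1$. The law of the data is invariant under rotations that fix $e_1$. We may therefore take $E$ to be uniformly distributed among such matrices and independent of the data.

W.h.p. the matrix $H^{-1}$ and the rows of $XH^{-1}$ have bounded norm. Concentration on the sphere, (13) and Proposition 3 give
$$E'\hat b\xrightarrow{d}\mathcal N(0,\sigma^2I_k),\qquad E'H^{-1}E\to\frac\lambda\kappa I_k,\qquad\max_{i,j}|(XH^{-1}E)_{ij}|\to0,\tag{16}$$
where the last two limits hold in probability.

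**A coordinate.** For the unit vector $f=\nu_jO\Sigma^{-1/2}e_j$,
$$\sqrt n\,\nu_j\hat\beta_j=f'\hat b,\qquad\sqrt n\,\nu_j\beta_j=\sqrt n\,\gamma f_1,\qquad n\nu_j^2\,\mathrm{se}_j^2=f'H^{-1}f.$$
If $\gamma>0$, the hypothesis gives $f_1=O(n^{-1/2})$. If $\gamma=0$, choose $O$ so that $f_1=0$. In both cases $f_1(\hat b_1-a\sqrt n)=o_P(1)$. Applying (16) to the normalized remainder of $f$ proves Theorem 3(c).

**The LLR.** The null hypothesis takes the form $E'b=0$ with $E$ as above. When $\gamma=0$, we again choose $O$ to ensure this. Put
$$\delta=-H^{-1}E(E'H^{-1}E)^{-1}E'\hat b,\qquad\|d\|_H^2=d'Hd.$$
Then $\hat b+\delta$ satisfies the constraint. By (16), $\|X\delta\|_\infty=o_P(1)$ and $\|\delta\|_H^2\xrightarrow{d}(\kappa\sigma^2/\lambda)\chi^2_k$.

Adding $h$ to $\eta$ changes each $\pi_{kj}$ by a factor between $e^{-2\|h\|_\infty}$ and $e^{2\|h\|_\infty}$. So (4) gives the comparison, familiar from [3, 15],
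$$e^{-2\|h\|_\infty}\nabla^2L(\eta)\preceq\nabla^2L(\eta+h)\preceq e^{2\|h\|_\infty}\nabla^2L(\eta).\tag{17}$$
Consequently,
$$F(\hat b+\delta)-F(\hat b)=\tfrac12\|\delta\|_H^2+o_P(1).$$

It remains to show that $\hat b+\delta$ is nearly optimal under the constraint. If $E'd=0$, then $d'H\delta=0$. Hence (17) gives $|d'\nabla F(\hat b+\delta)|\le o_P(1)\|d\|_H$, uniformly in such $d$. If also $\|d\|_H\le1$, then $\|Xd\|_\infty\le C$, and a further use of (17) yields
$$F(\hat b+\delta+d)\ge F(\hat b+\delta)-o_P(1)\|d\|_H+c\|d\|_H^2.$$
By convexity, the constrained minimum is attained in $\|d\|_H<1$ w.h.p., and it equals $F(\hat b+\delta)+o_P(1)$. This proves Theorem 4.

### 4.7 Completing the proofs

**Theorem 1.** Existence below the threshold follows from Propositions 1 and 2. For $\kappa>\kappa_\star$ we argue as in [10]. Consider the cone of monotone directions (see [16]),
$$\mathcal K=\{h\in\mathbb R^n:\ h_k\ge h_j\text{ whenever }\Delta_k=1\text{ and }T_j\ge T_k\},$$
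and let $\mathcal Q=\mathcal K+\operatorname{span}\{(Z_i)_i\}$.

Choose $x,m$ for which the expectation in (1) equals some $\kappa'<\kappa$. For a standard Gaussian vector $\mathbf G$, put $h_i=m(T_i)$ if $\Delta_i=1$, and $h_i=(G_i+xZ_i)\wedge m(T_i)$ otherwise. Then $h\in\mathcal K$. By the law of large numbers,
$$\mathbb E[\operatorname{dist}^2(\mathbf G,\mathcal Q)\mid W_1,\dots,W_n]\le(\kappa'+o_P(1))n.$$

By [1, Theorem I], a uniformly random $d$-dimensional subspace meets a closed convex cone $\mathcal Q\subset\mathbb R^n$ nontrivially with probability at least $1-\varepsilon$, provided
$$d\ge\mathbb E\operatorname{dist}^2(\mathbf G,\mathcal Q)+\sqrt{8n\log(4/\varepsilon)}.$$
Applying this to the range of $A$ shows that w.h.p. $Xb\in\mathcal K$ for some $b\ne0$.

Every term of $F$ is nonincreasing in the direction $b$. The risk set of the first event has $n-o_P(n)$ members, so $Xb$ is not constant on it by Lemma 1(ii). The term of that event is therefore strictly decreasing in the direction $b$, from any starting point. Hence $F$ has no minimizer.

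**Theorem 2.** Existence is Proposition 1. By (13) and Proposition 3, every component of a solution is the limit of a statistic defined without reference to that solution. This proves uniqueness. A solution with $\kappa>\kappa_\star$ would make Proposition 2 contradict Theorem 1. The case $\gamma=0$ of the claim about $a_\star$ was settled after (13), and Appendix B treats $\gamma>0$.

**Theorem 5.** By Proposition 3 and state evolution, $\|\hat r\|^2/n\to\mathbb Er^2$, and for each $y>0$,
$$\frac1n\sum_i(1+y\hat w_i)^{-1}\to\mathbb E(1+yw)^{-1}.$$
The limit is strictly decreasing in $y$. So $\hat\lambda$ exists w.h.p. and tends to $\lambda_\star$. Hence $\hat\omega\to\lambda_\star\mathbb Er^2/\kappa=\omega_\star$.

Next, $\|\hat\xi-\xi^\ell\|=o_*(\sqrt n)$. Thus $\|\hat\xi\|^2/n\to a_\star^2+\kappa\sigma_\star^2$, which gives $\hat a\to a_\star$. By independence of the censoring,
$$\operatorname{Ave}\{\hat\xi_i:T_i\ge u\}\to a_\star\,\mathbb E[Z\mid T^\circ\ge u]=-a_\star\varphi_q(\gamma).$$
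The Kaplan–Meier estimate $\hat q$ is consistent. The function $\varphi$ is jointly continuous and, by Appendix B, strictly increasing in $\gamma$. For $\gamma>0$ we conclude that $\hat\gamma$ exists w.h.p., that $\hat\gamma\to\gamma$, and that $\hat\alpha\to\alpha_\star$. Since $\beta_j/\mathrm{se}_j=O_P(1)$, Slutsky's theorem finishes the proof. ∎

## 5 Implications and Open Questions

When the number of covariates is a fixed fraction of the number of subjects, the usual Wald and likelihood-ratio tests for the Cox model need a correction. One number, computed from the martingale residuals, supplies it. The correction requires no knowledge of the covariance, the hazard or the censoring law, and it is valid at every $\kappa$ below the existence threshold.

Several questions remain. We have not treated the boundary case $\kappa=\kappa_\star$. Simulations in [11, 26] suggest that $\alpha_\star>1$ for $\gamma>0$ and that $\omega_\star>1$, and we have not proved these inequalities in general. Our proofs also use Gaussian covariates that are constant in time. Other designs, and time-dependent covariates in particular, will need further ideas.

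## References

[1] D. Amelunxen, M. Lotz, M. B. McCoy and J. A. Tropp. Living on the edge: phase transitions in convex programs with random data. *Inf. Inference* 3, 2014.

[2] P. K. Andersen and R. D. Gill. Cox's regression model for counting processes: a large sample study. *Ann. Statist.* 10, 1982.

[3] F. Bach. Self-concordant analysis for logistic regression. *Electron. J. Stat.* 4, 2010.

[4] M. Bayati and A. Montanari. The dynamics of message passing on dense graphs, with applications to compressed sensing. *IEEE Trans. Inform. Theory* 57, 2011.

[5] P. C. Bellec. Observable adjustments in single-index models for regularized M-estimators. arXiv:2204.06990.

[6] P. C. Bellec and T. Koriyama. Phase transitions for the existence of unregularized M-estimators in single index models. 2025.

[7] R. Berthier, A. Montanari and P.-M. Nguyen. State evolution for approximate message passing with non-separable functions. *Inf. Inference* 9, 2020.

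[8] E. Bolthausen. An iterative construction of solutions of the TAP equations for the Sherrington–Kirkpatrick model. *Comm. Math. Phys.* 325, 2014.

[9] N. E. Breslow. Discussion of the paper by D. R. Cox. *J. Roy. Statist. Soc. B* 34, 1972.

[10] E. J. Candès and P. Sur. The phase transition for the existence of the maximum likelihood estimate in high-dimensional logistic regression. *Ann. Statist.* 48, 2020.

[11] A. C. C. Coolen, J. E. Barrett, P. Paga and C. J. Perez-Vicente. Replica analysis of overfitting in regression models for time-to-event data. *J. Phys. A* 50, 2017.

[12] D. R. Cox. Regression models and life-tables. *J. Roy. Statist. Soc. B* 34, 1972.

[13] K. R. Davidson and S. J. Szarek. Local operator theory, random matrices and Banach spaces. In *Handbook of the Geometry of Banach Spaces I*, 2001.

[14] D. Donoho and A. Montanari. High dimensional robust M-estimation: asymptotic variance via approximate message passing. *Probab. Theory Related Fields* 166, 2016.

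[15] J. Huang, T. Sun, Z. Ying, Y. Yu and C.-H. Zhang. Oracle inequalities for the lasso in the Cox model. *Ann. Statist.* 41, 2013.

[16] M. Jacobsen. Existence and unicity of MLEs in discrete exponential family distributions. *Scand. J. Statist.* 16, 1989.

[17] B. S. Kashin. Diameters of some finite-dimensional sets and classes of smooth functions. *Izv. Akad. Nauk SSSR Ser. Mat.* 41, 1977.

[18] E. Massa. Proportional asymptotics of piecewise exponential proportional hazards models. Preprint, 2025.

[19] E. Massa and A. C. C. Coolen. Observable asymptotics of regularized Cox regression models with standard Gaussian designs: a statistical mechanics approach. Preprint, 2024.

[20] E. Massa, A. Mozeika and A. C. C. Coolen. Replica analysis of overfitting in regression models for time to event data: the impact of censoring. *J. Phys. A* 57, 2024.

[21] J. W. Silverstein and Z. D. Bai. On the empirical distribution of eigenvalues of a class of large dimensional random matrices. *J. Multivariate Anal.* 54, 1995.

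[22] P. Sterzinger. Proportional-limit asymptotics for Diaconis–Ylvisaker-penalised logistic regression with fitted intercept. arXiv:2609.09831.

[23] P. Sur and E. J. Candès. A modern maximum-likelihood theory for high-dimensional logistic regression. *Proc. Natl. Acad. Sci. USA* 116, 2019. arXiv:1803.06964.

[24] P. Sur, Y. Chen and E. J. Candès. The likelihood ratio test in high-dimensional logistic regression is asymptotically a rescaled chi-square. *Probab. Theory Related Fields* 175, 2019.

[25] S. Yadlowsky, T. Yun, C. McLean and A. D'Amour. SLOE: a faster method for statistical inference in high-dimensional logistic regression. *NeurIPS*, 2021.

[26] X. Zhang, H. Zhou and H. Ye. A modern theory for high-dimensional Cox regression models. arXiv:2204.01161.

[27] Q. Zhao, P. Sur and E. J. Candès. The asymptotic distribution of the MLE in high-dimensional logistic models: arbitrary covariance. *Bernoulli* 28, 2022.

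## Appendix A. Proof of Lemma 1

For $N\ge d$, the singular values of an $N\times d$ standard Gaussian matrix lie within $\sqrt d+x$ of $\sqrt N$ with probability at least $1-2e^{-x^2/2}$ [13]. This gives $\|X\|\le3$ w.h.p.

The number of subsets of $[n]$ of size at most $\lceil\varepsilon_0n\rceil$ grows at an exponential rate that tends to zero with $\varepsilon_0$. For small $\varepsilon_0$, a union bound therefore gives the following two facts w.h.p.

* For every $I$ of size $\lceil\varepsilon_0n\rceil$, the $p\times|I|$ matrix $X_I'$ has smallest singular value at least $\sqrt\kappa/2$.
* For every $J$ with $|J|\ge(1-\varepsilon_0)n$, the matrix $X_J$ with centered columns has smallest singular value at least $(1-\sqrt\kappa)/2$. Up to an isometry, this is a $(|J|-1)\times p$ Gaussian matrix.

The second fact is (ii). For (i), let $I$ index the largest entries of $z$ in absolute value. Then $\|z_{I^c}\|\le\|z\|_1/\sqrt{|I|}$ and $(\sqrt\kappa/2)\|z_I\|\le\|X'z\|+3\|z_{I^c}\|$. ∎

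## Appendix B. Two monotonicity facts

**If $\gamma>0$, then $a_\star>0$.** Given $(T,\Delta)=(t,\delta)$, the density of $Z$ is proportional to
$$\exp\{-z^2/2+\delta\gamma z-\Lambda_0(t)e^{\gamma z}\}.$$
Let $\bar z(t,\delta)$ be its mean. For $t'>t$, the ratio of the density at $(t',\delta)$ to the density at $(t,1)$ is strictly decreasing in $z$. Hence $\bar z(t',\delta)<\bar z(t,1)$.

Suppose $a_\star\le0$. For fixed $(T,\Delta,G)$, the weight $e^\eta$ is then nonincreasing in $Z$, so
$$\mathbb E[Ze^\eta\mid T,\Delta]\le\bar z(T,\Delta)\,\mathbb E[e^\eta\mid T,\Delta].$$
Put $R(t)=\mathbb E[Ze^\eta1\{T\ge t\}]/S(t)$. It follows that $R(t)<\bar z(t,1)$ for every $t\in\mathcal T$ that is not an atom of $T$. By Fubini's theorem,
$$\mathbb E[rZ]=\mathbb E[\Delta\{\bar z(T,1)-R(T)\}]>0,$$
which contradicts (3).

**The function $\varphi_q$ is strictly increasing.** Let $\gamma<\gamma'$, with corresponding values $y,y'$. The function $D(z)=\exp(-ye^{\gamma z})-\exp(-y'e^{\gamma'z})$ has Gaussian mean zero. It changes sign exactly once, from negative to positive, at some $z_0$. Therefore
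$$q\{\varphi_q(\gamma')-\varphi_q(\gamma)\}=\mathbb E[(Z-z_0)D(Z)]>0.$$

## Appendix C. The inflation factor is unbounded

Assume $\gamma=0$ and no censoring, and use the minimizer $\eta$ from Section 4.2. Since $\mathbb Ew=1$, Jensen's inequality and (3) give $\lambda\ge\kappa/(1-\kappa)$. Also $a=0$, so
$$\|r\|^2=\kappa\omega_\star/\lambda,\qquad\|\eta\|^2=(1-\kappa)\lambda\omega_\star.$$
With $x=\omega_\star\sqrt{1-\kappa}$, these imply $\|r\|\le\sqrt x$ and $\|r\|\,\|\eta\|\le x$.

Let $t_1,t_2$ be the $1/3$ and $2/3$ quantiles of $T$, and put
$$f(t)=\int_{t_1}^{t_2}1\{t\ge u\}\,d\log S(u).$$
From $\mathcal L(\eta)\le\mathcal L(0)\le0$ and (6), we get $\log S(t_1)\le9(1+\|\eta\|)$ and $\log S(t_2)\ge-2(1+\|\eta\|)$. So $|f|\le11(1+\|\eta\|)$. On the other hand, (7) gives
$$\mathbb E[rf(T)]=-\int_{t_1}^{t_2}\Lambda\,dS=\mathbb E[w1\{t_1\le T\le t_2\}]\ge\tfrac13-\|r\|.$$
Hence $1/3\le12\sqrt x+11x$. This bounds $x$ below by an absolute constant $c>0$, so $\omega_\star\ge c/\sqrt{1-\kappa}$. ∎
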